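# $(\infty,n)$-categories with adjoints are $n$-dualizable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every enriched $(\infty,n)$-category with adjoints defines an $n$-dualizable presentable $n$-category, and we determine exactly when it is $(n+1)$-dualizable. We also prove that locally rigid $E_k$-monoidal categories are $(k+1)$-dualizable. These results are unconditional. Combined with the cobordism hypothesis, they give factorization homology of $(\infty,n)$-categories with adjoints over closed framed $n$-manifolds for every $n$, together with its functoriality for finite covers and a non-stable cyclotomic trace.

## 1. Introduction

Throughout, "category" means $\infty$-category and "$n$-category" means $(\infty,n)$-category. An $n$-category *has adjoints* if every $k$-morphism with $0<k<n$ has a left and a right adjoint.

Ayala, Mazel-Gee and Rozenblyum [AMR] identify the cyclic nerve $\mathrm{HH}(C)$ of a category with factorization homology over the circle. They show that the monoid of framed self-covers of the circle acts on it, and that the trace $\mathrm{Obj}(C)\to \mathrm{HH}(C)$ is invariant. The larger goal is to integrate $n$-categories with adjoints over framed $n$-manifolds. They record that for $n>2$ this construction "has yet to be established".

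The algebraic fact behind the case $n=1$ is that presheaves on $C$ form a dualizable presentable category, whose dimension is $\mathrm{HH}(C)$. We prove the corresponding fact for all $n$.

### Known results

- **$E_n$-algebras.** These are the $n$-categories with a single $k$-morphism for each $k<n$, so the adjoint condition is vacuous. Their field theories were outlined by Lurie [L, §4.1] and constructed by Scheimbauer [Sc]. Gwilliam and Scheimbauer proved their $n$-dualizability [GS]. Lurie's criterion for $(n+1)$-dualizability was proved in 2026 by Bustillo Vazquez [BV] and by Scheimbauer, Steffens and Stewart [SSS].
- **Categories with nontrivial adjoints.** Rigid monoidal categories are 2-dualizable [BN, DSS, BJS], and rigid braided categories are 3-dualizable [BJS]. There are higher results under finiteness or separability hypotheses [De, GJ]. The statement for locally rigid $E_k$-monoidal categories is called long-expected folklore in [SSS, §1.2], where a proof is announced for future work.
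- **Factorization homology of $n$-categories.** This is constructed in [AFR] for $n\le2$. Covering symmetries are constructed for the circle in [AMR], and for the 2-torus with 2-algebra coefficients in [AFH].

### New results

Let $\mathcal V$ be a presentably symmetric monoidal category. Put $\mathrm{Cat}_0(\mathcal V)=\mathcal V$, and let $\mathrm{Cat}_n(\mathcal V)$ consist of the small categories enriched in $\mathrm{Cat}_{n-1}(\mathcal V)$. Let $\mathrm{Cat}_n^{\rm adj}(\mathcal V)$ be the full subcategory of those whose underlying $n$-category has adjoints.

Let $n\mathrm{Pr}_{\mathcal V}$ be Stefanich's symmetric monoidal $(n+1)$-category of $\mathcal V$-linear presentable $n$-categories [St]. Taking presheaves at every level gives a functor $P_n:\mathrm{Cat}_n(\mathcal V)\to n\mathrm{Pr}_{\mathcal V}$, recalled in §2.

**Theorem A.** *Let $n\ge1$ and $C,D\in\mathrm{Cat}_n^{\rm adj}(\mathcal V)$.*

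1. *$P_nC$ is $n$-dualizable.*
2. *For every functor $f:C\to D$, the morphism $P_nf$ is $n$-times right adjunctible.*
3. *For $1\le m<n$, a morphism $F:P_nC\to P_nD$ is $m$-times right adjunctible if and only if each value $F(c)(d)\in(n-1)\mathrm{Pr}_{\mathcal V}$ is $m$-dualizable.*

No finiteness or separability is assumed.

The *center* of $X\in n\mathrm{Pr}_{\mathcal V}$ is the $\mathcal V$-linear category obtained from $\mathrm{End}(X)$ by taking endomorphisms of the identity $n-1$ times. Call $C\in\mathrm{Cat}_n^{\rm adj}(\mathcal V)$ *smooth* if the unit $e$ of the center of $P_nC$ is atomic. This means that $\mathrm{Hom}(e,-)$ preserves colimits and $\mathcal V$-tensors.

**Theorem B.** *For $n\geq 1$ and $C\in\mathrm{Cat}_n^{\rm adj}(\mathcal V)$, the object $P_nC$ is $(n+1)$-dualizable if and only if both of the following hold:*

1. *Every object of $n$-morphisms of $C$ is dualizable in $\mathcal V$.*
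2. *$C$ and all its iterated hom-categories of positive dimension are smooth.*

An algebra in $1\mathrm{Pr}_{\mathcal V}$ is *locally rigid* if its underlying object is dualizable and its multiplication has a right adjoint as a map of bimodules.

**Theorem C.** *For $k\geq 1$, if $A$ is a locally rigid $E_k$-algebra in $1\mathrm{Pr}_{\mathcal V}$, then its $k$-fold iterated module category is $(k+1)$-dualizable in $(k+1)\mathrm{Pr}_{\mathcal V}$.*

Let $\mathrm{Cov}_n$ be the category of closed framed $n$-manifolds and framed finite covering maps, and let $\mathrm{Mfd}_n$ be its maximal subgroupoid.

**Theorem D.** *Assume the cobordism hypothesis, as stated in §8.*

1. *There is a symmetric monoidal functor*
$$\textstyle\int:\mathrm{Cat}_n^{\rm adj}(\mathcal V)\to\mathrm{Fun}^\otimes(\mathrm{Mfd}_n,\mathcal V).$$
*Each $\int_{(-)}C$ is the top level of a fully extended field theory with value $P_nC$ on the point.*
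2. *For the torus with its Lie framing, $\int_{T^n}C$ is the $n$-fold iterated cyclic nerve of $C$.*
3. *If $\mathcal V$ is the category $\mathcal S$ of spaces, then $\int_{(-)}C$ extends, naturally in $C$, to a symmetric monoidal functor $\mathrm{Cov}_n^{\rm op}\to\mathcal S$. There is a natural trace*
$$\mathrm{Obj}(C)\longrightarrow\lim_{M\in\mathrm{Cov}_n^{\rm op}}\textstyle\int_MC .$$

Thus the framed self-covers of any $M$ act on $\int_MC$, and the trace is invariant. For $M=S^1$ these are the assertions of Theorems A and B of [AMR].

**Scope.** Only Theorem D uses the cobordism hypothesis, whose proof is sketched in [L]; see also the preprint [GP]. Theorem D therefore does not supply the independent construction sought in [AF], and it does not treat stratified spaces. We work in $n\mathrm{Pr}_{\mathcal V}$ throughout and do not compare it with other models of higher Morita categories.

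**Method.** The main tool is Theorem 4.4, which says that higher adjunctibility descends along monadic morphisms. It is a non-split analogue of the condensations of [GJ]. The adjoints of $C$ enter through Lemma 5.2. That lemma generalizes the fact, used in [DSS, BJS], that lax module functors over rigid categories are strong.

## 2. Setting

Fix an inaccessible cardinal $\kappa$ bounding the small sets, and work in a larger universe. "Compact" means $\kappa$-compact. Let $\mathrm{Pr}$ consist of the $\kappa$-compactly generated categories and the functors preserving colimits and compact objects. Put
$$\mathsf V_0=\mathrm{Ind}_\kappa(\mathcal V),\qquad \mathsf V_{n+1}=\mathrm{Mod}_{\mathsf V_n}(\mathrm{Pr}).$$
Each $\mathsf V_n$ is a commutative algebra in $\mathrm{Pr}$, and its compact objects form $n\mathrm{Pr}_{\mathcal V}$ [St; Ao, §2]. For $n\ge1$, small coproducts in $\mathsf V_n$ are products of the underlying categories. We denote them by $\oplus$.

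An object of $\mathsf V_{k+1}$ is a $\mathsf V_k$-enriched category, or *$\mathsf V_k$-category*, and linear functors are enriched functors [He]. In particular, $\mathsf V_k$ is enriched in itself, with $\mathrm{End}(1)=\mathsf V_{k-1}$.

Let $\mathcal B$ be a $\mathsf V_k$-category with $k\ge1$. Each $\mathcal B(x,y)$ is presentable and is a $\mathsf V_{k-1}$-category. Composition is bilinear, preserves compact objects, and preserves colimits in each variable. The morphisms $x\to y$ are the compact objects of $\mathcal B(x,y)$. Iterating this description gives the underlying $(k+1)$-category of $\mathcal B$. We write horizontal composition by juxtaposition and vertical composition by $\circ$.

We use the following standard facts about enriched presheaves [Hi, Be1, RZ].

**(P1)** The presheaf functor $P$, from $\mathsf V_{n-1}$-categories to $\mathsf V_n$, is symmetric monoidal. It is left adjoint to passage to compact objects.

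**(P2)** Let $\mathcal E$ be a $\mathsf V_{n-1}$-category with a small set $S$ of objects and compact hom-objects. The representables $h_x$ define a morphism $L:1^{\oplus S}\to P\mathcal E$. Its right adjoint $U$, evaluation at the objects, is linear, colimit-preserving and conservative. Moreover,
$$(ULA)_x=\coprod_y\mathcal E(x,y)\otimes A_y.$$

**(P3)** For such $\mathcal E$, the module $P\mathcal E$ is dual to $P(\mathcal E^{\rm op})$. Hence $\mathrm{End}(P\mathcal E)\simeq P(\mathcal E^{\rm op}\otimes\mathcal E)$.

The bar resolution shows that a presheaf on $\mathcal E$ is compact exactly when its values are. So $U$ and the duality data are morphisms of $\mathsf V_n$.

Let $P_0$ be the inclusion of $\mathcal V$ in $\mathsf V_0$. Define $P_nC$ by applying $P_{n-1}$ to the hom-objects of $C$ and then applying $P$. The functor $P_n$ is symmetric monoidal and preserves small colimits. By induction $P_nC$ is dualizable, and hence compact.

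By (P1), the functor taking an object of $\mathsf V_k$ to its underlying $k$-category of compact objects is a lax symmetric monoidal right adjoint. In particular it preserves limits. Changing enrichment along it defines the underlying higher categories described above.

Finally, $\mathrm{Cat}_n^{\rm adj}(\mathcal V)$ contains the unit and is closed under tensor products. Indeed, for $k<n$, every $k$-morphism of $C\otimes D$ is equivalent to a tensor product of $k$-morphisms.

## 3. Adjunctibility

Let $\mathcal B$ be a $\mathsf V_k$-category and let $0\le m\le k$. Following [JS], we define *$m$-times right adjunctible* morphisms, abbreviated $R_m$. Every morphism is $R_0$. A morphism $f:x\to y$ is $R_m$ if it has a right adjoint $f^R$ whose unit $\eta_f$ and counit $\epsilon_f$ are $R_{m-1}$ in $\mathcal B(x,x)$ and $\mathcal B(y,y)$.

The following properties are immediate by induction.

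- Equivalences are $R_m$, and enriched functors preserve $R_m$. In particular, whiskering preserves $R_m$.
- Composites of $R_m$ morphisms are $R_m$, since
$$\eta_{gf}=(f^R\eta_gf)\circ\eta_f,\qquad \epsilon_{gf}=\epsilon_g\circ(g\epsilon_fg^R).\tag{1}$$
- In a product, $R_m$ is checked factorwise.
- If $\Phi$ is a contravariant enriched functor and $f$ is $R_m$ with $m\ge1$, then $\Phi(f^R)$ is $R_m$, with right adjoint $\Phi(f)$.

The next two lemmas are known [L, Remark 3.4.22; Ar]. We include the short proofs.

**Lemma 3.1.** *If $f$ is $R_{m+1}$, then $f^R$ is $R_m$. If $m\ge1$, then $f^R\dashv f$ with unit $\epsilon_f^R$ and counit $\eta_f^R$.*

*Proof.* Taking right adjoints of the triangle identities gives the second statement. The first follows by induction on $m$. ∎

Call a morphism *fully $m$-adjunctible* if it belongs to a doubly infinite chain of adjunctions whose units and counits are fully $(m-1)$-adjunctible. For $m=0$ there is no condition. An object is *$m$-dualizable* if it is dualizable and its evaluation and coevaluation are fully $(m-1)$-adjunctible.

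A compact object $X\in\mathsf V_n$ is an endomorphism of the unit of $\mathsf V_{n+1}$. As such, it is $R_m$ precisely when it is dualizable and $\mathrm{ev}_X$ and $\mathrm{coev}_X$ are $R_{m-1}$.

**Lemma 3.2.** *For $1\le m\le n+1$, the object $X$ is $m$-dualizable if and only if it is $R_m$.*

*Proof.* Only "if" needs proof. Let $\mathcal K$ be a class of $R_m$ morphisms containing a left and a right adjoint of each of its members. We show by induction that its members are fully $m$-adjunctible. The case $m=1$ is clear.

For $m\ge2$, let $\mathcal K'$ consist of all arrows isomorphic to a unit or counit of an adjunction in $\mathcal K$. These are $R_{m-1}$. If $(\eta,\epsilon)$ exhibits $f\dashv g$ in $\mathcal K$, then $(\epsilon^R,\eta^R)$ exhibits $g\dashv f$. So $\mathcal K'$ contains right adjoints of its members.

Applying this twice shows that $(\eta^{RR},\epsilon^{RR})$ exhibits $f\dashv g$. By uniqueness of adjunction data, $\eta^{RR}\cong\eta$ and $\epsilon^{RR}\cong\epsilon$ as arrows. So $\mathcal K'$ also contains left adjoints, and the induction applies.

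Now take $\mathcal K=\{X,X^\vee\}$. The symmetry of $\otimes$ shows that it satisfies the hypothesis. ∎

**Lemma 3.3.** *Let $n\ge1$.*

1. *For a map $\phi:S\to T$ of small sets, $\phi_!:1^{\oplus S}\to1^{\oplus T}$ is $R_n$ in $\mathsf V_n$. Hence its right adjoint $\phi^*$ is $R_{n-1}$.*
2. *Small direct sums of $R_m$ morphisms are $R_m$. A morphism $\bigoplus_sX_s\to Y$ is $R_m$ if and only if each component is.*

*Proof.* (1) The unit and counit of $\phi_!\dashv\phi^*$ are morphisms in $\prod_{S\times S}\mathsf V_{n-1}$ and $\prod_{T\times T}\mathsf V_{n-1}$. Their entries are again induced by maps of sets, so induction applies.

(2) The functor $\oplus$ is enriched, which gives the first statement. A morphism $(f_s)$ is the composite of $\bigoplus f_s$ with $Y\otimes(S\to *)_!$. Conversely, the inclusion of a summand is a sum of an identity and of morphisms $X_t\otimes(\emptyset\to *)_!$. ∎

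## 4. Descent

Let $\mathcal B$ be a $\mathsf V_k$-category with $k\ge1$. A morphism $p:x'\to x$ is a *cover* if it has a right adjoint and
$$p^R(-):\mathcal B(z,x)\to\mathcal B(z,x')$$
is conservative for every $z$.

Equivalently, the bar augmentation
$$|(pp^R)^{\bullet+1}|\longrightarrow1_x\tag{2}$$
is invertible. Indeed, the augmented simplicial object splits after composition with $p^R$. Conversely, if (2) is invertible, then every $h\in\mathcal B(z,x)$ is naturally the colimit of $(pp^R)^{\bullet+1}h$.

The first description shows that covers compose. The second shows that enriched functors preserve covers, because they preserve colimits in hom-categories. It also shows that $\Phi(p^R)$ is a cover when $\Phi$ is contravariant, and that the morphism $L$ of (P2) is a cover.

**Lemma 4.1.** *Let $L:X'\to X$ be a cover in $\mathsf V_k$, where $k\ge2$, and let $U$ be its right adjoint. For $j\ge2$, a $j$-morphism of $X$ is invertible, respectively has a right adjoint, if its image under $U$ has that property.*

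*Proof.* For $a,b\in X$, the bar resolution gives
$$X(a,b)\simeq\mathrm{Tot}\ X((LU)^{\bullet+1}a,b).$$
The projection to the zeroth term is $U:X(a,b)\to X'(Ua,Ub)$. Every other projection factors through this one.

Pass to underlying higher categories, which preserves the limit. In a limit of higher categories, a morphism is invertible if all its images are. The same holds for having a right adjoint: left adjoints form a union of components of the space of morphisms, corepresented by a suspension of the walking adjunction [RV, Theorem 4.4.11]. ∎

**Lemma 4.2.** *Let $k\ge2$. If $p:x'\to x$ is a cover and $\epsilon_p$ has a right adjoint, then $\epsilon_p$ is a cover in $\mathcal B(x,x)$.*

*Proof.* By a triangle identity, $p^R\epsilon_p$ has a section. Composition with $p^R\epsilon_p$ is therefore essentially surjective, so its right adjoint is conservative. Thus $p^R\epsilon_p$ is a cover.

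The bar augmentation of $\epsilon_p$ is a 2-morphism of $\mathcal B(x,x)$, and we have just shown that $p^R(-)$ makes it invertible. Apply Lemma 4.1 to the cover $\mathcal B(x,p):\mathcal B(x,x')\to\mathcal B(x,x)$. ∎

For $a\in\mathcal B(x,y)$, let $[a,-]$ denote the right adjoint of $a(-):\mathcal B(z,x)\to\mathcal B(z,y)$. By the enriched Yoneda lemma, $[a,b]$ is a contravariant enriched functor of $a$. If $a$ has a right adjoint, then $[a,b]=a^Rb$.

**Lemma 4.3.** *A morphism $f:x\to y$ has a right adjoint in each of the following cases.*

1. *There is a cover $p:x'\to x$ such that $fp$ has a right adjoint.*
2. *We have $k\ge2$, and there is a cover $\pi:g\to f$ in $\mathcal B(x,y)$ such that $g$ has a right adjoint.*

*Proof.* The maps
$$\mathrm{Hom}(c,[a,1_y])=\mathrm{Hom}(ac,1_y)\to\mathrm{Hom}(acf,f)=\mathrm{Hom}(cf,[a,f])$$
define an enriched natural transformation $\theta_a:[a,1_y]f\to[a,f]$. It is invertible whenever $a$ has a right adjoint.

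Suppose that $\theta_f$ is invertible, and put $r=[f,1_y]$. The evaluation $fr\to1_y$ and the map $1_x\to[f,f]\simeq rf$ satisfy one triangle identity by construction. They satisfy the other by the universal property of $r$. Moreover, $r$ is compact, because $\mathrm{Map}(r,-)=\mathrm{Map}(1_x,(-)f)$. So it suffices to prove that $\theta_f$ is invertible.

In case (1), we have $p^R[f,-]=[fp,-]=(fp)^R(-)$. Hence $p^R\theta_f$ is invertible, and so is $\theta_f$.

In case (2), write $\theta:\Phi\to\Psi$. The morphisms $\Phi(\pi^R):\Phi g\to\Phi f$ and $\Psi(\pi^R):\Psi g\to\Psi f$ are covers in $\mathcal B(x,x)$. Applying $\mathrm{Hom}(h,-)$, for $h\in\mathcal B(x,x)$, gives two adjunctions whose right adjoints are conservative and preserve colimits. Both are therefore monadic.

Since $\theta$ is enriched, it commutes with both adjoints and with the units. Since $\theta_g$ is invertible, $\theta$ identifies the base categories and the monads. Thus $\mathrm{Hom}(h,\theta_f)$ is an equivalence for every $h$, by [HA, Corollary 4.7.3.16]. ∎

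An *$R_m$-cover* is a cover that is $R_m$.

**Theorem 4.4 (Descent).** *Let $\mathcal B$ be a $\mathsf V_k$-category.*

- **(a)** *For $m\le k$: if $p$ is an $R_m$-cover and $fp$ is $R_m$, then $f$ is $R_m$.*
- **(b)** *For $m<k$: if $p$ is an $R_{m+1}$-cover and $p^Rf$ is $R_m$, then $f$ is $R_m$.*
- **(c)** *For $1\le m<k$: if $g,f:x\to y$ are morphisms, $g$ is $R_m$, and $\pi:g\to f$ is an $R_m$-cover in $\mathcal B(x,y)$, then $f$ is $R_m$.*

*Proof.* We use induction on $m$, for all $\mathcal B$ at once. For $m=0$ there is nothing to prove. Let $m\ge1$.

*(a)* By Lemma 4.3(1), $f$ has a right adjoint. This settles $m=1$. For $m\ge2$, Lemma 4.2 shows that $\epsilon_p$ is an $R_{m-1}$-cover, and hence so is $f\epsilon_pf^R$. Formula (1) and a triangle identity give
$$\epsilon_f\circ(f\epsilon_pf^R)=\epsilon_{fp},\qquad
\eta_f\circ\epsilon_p=(\epsilon_pf^Rf\epsilon_p)\circ(p\,\eta_{fp}\,p^R).$$
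Both right sides are $R_{m-1}$. By (a) for $m-1$, so are $\epsilon_f$ and $\eta_f$.

*(c)* By Lemma 4.3(2), $f$ has a right adjoint. The contravariant enriched functor $t=[-,1_y]$ takes a 2-morphism between left adjoints to its mate. Thus $t(\pi^R):g^R\to f^R$ is $R_m$. Its right adjoint $t(\pi)$ is $R_{m-1}$ by Lemma 3.1. The mate identities read
$$\epsilon_f\circ(\pi f^R)=\epsilon_g\circ(g\,t(\pi)),\qquad
(f^R\pi^R)\circ\eta_f=(t(\pi^R)\,g)\circ\eta_g .$$
Both right sides are $R_{m-1}$, and both $\pi f^R$ and $f^R\pi$ are $R_m$-covers. So $\epsilon_f$ is $R_{m-1}$ by (a) for $m-1$, and $\eta_f$ is $R_{m-1}$ by (b) for $m-1$.

*(b)* By Lemma 4.2, $\epsilon_pf:pp^Rf\to f$ is an $R_m$-cover. Its source is $R_m$. Apply (c). ∎

## 5. Proof of Theorem A

In the next two results, $n\ge2$, and $\mathcal E$, $S$ and $L\dashv U$ are as in (P2).

**Proposition 5.1.** *Let $X=P\mathcal E$.*

1. *Suppose $L$ is $R_m$, where $1\le m\le n$. Then $\mathrm{ev}_X$ is $R_m$ if and only if every $\mathcal E(x,y)$ is $m$-dualizable.*
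2. *If $L$ and $\epsilon_L$ are $R_{n-1}$, then $\mathrm{coev}_X$ is $R_{n-1}$.*

*Proof.* (1) The functor $\mathrm{Hom}(-,1)$ is enriched and contravariant. So $U^\vee:1^{\oplus S}\to X^\vee$ is an $R_m$-cover, and hence so is
$$q=U^\vee\otimes L:1^{\oplus S\times S}\to X^\vee\otimes X.$$
The components of $\mathrm{ev}_X\,q$ are the objects $\mathcal E(x,y)$, regarded as endomorphisms of $1$. Apply Theorem 4.4(a) and Lemmas 3.2 and 3.3.

(2) Identify morphisms $1\to X^\vee\otimes X$ with endomorphisms of $X$. Then $\mathrm{coev}_X$ corresponds to $1_X$. The endomorphism $LU$ corresponds to $q\,\Delta_!\,\tau^*$, where $\Delta:S\to S\times S$ is the diagonal and $\tau:S\to *$. This composite is $R_{n-1}$ by Lemma 3.3.

By Lemma 4.2, $\epsilon_L$ is an $R_{n-1}$-cover from $q\,\Delta_!\,\tau^*$ to $\mathrm{coev}_X$. Apply Theorem 4.4(c). ∎

**Lemma 5.2.** *Suppose each $\mathcal E(x,y)$ is generated, under colimits and tensors, by morphisms that have right adjoints in $\mathcal E$. Let $m\le n-1$. Then a map of presheaves $\alpha:F\to G$ is $R_m$ if each $\alpha_x$ is $R_m$ in $\mathsf V_{n-1}$.*

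*Proof.* Assume $m\ge1$. It suffices to show that $\alpha$ has a right adjoint. The functor $U$ then carries its unit and counit to those of $U\alpha$, and Lemma 4.1 supplies the remaining adjoints one level at a time.

Call a commutative square between two left adjoints *adjointable* if its mate is invertible.

*Step 1.* Let $a:x\to y$ have a right adjoint $b$. We claim that the naturality square $\sigma_a:\alpha_xF(a)\simeq G(a)\alpha_y$ is adjointable. That is, we claim that
$$F(a)\,\alpha_y^R\longrightarrow\alpha_x^R\,G(a)\tag{3}$$
is invertible.

By contravariance, $F(b)\dashv F(a)$ and $G(b)\dashv G(a)$. So both sides of (3) are right adjoints. The corresponding map of left adjoints, $G(b)\alpha_x\to\alpha_yF(b)$, is the mate of $\sigma_a$ under these two adjunctions. This mate is $\sigma_b^{-1}$, because $\sigma$ is compatible with composition and is natural for the unit and counit of $a\dashv b$. This proves the claim.

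*Step 2.* Consider the action square
$$\begin{array}{ccc}ULUF&\longrightarrow&UF\\ \downarrow&&\downarrow\\ ULUG&\longrightarrow&UG.\end{array}\tag{4}$$
The $x$-component of its mate is a linear transformation between linear colimit-preserving functors
$$\bigoplus_y\mathcal E(x,y)\otimes G(y)\to F(x).$$
Its restriction along $a\otimes-:G(y)\to\mathcal E(x,y)\otimes G(y)$ is (3). As $a$ ranges over morphisms with right adjoints, the images of these functors generate the source. So (4) is adjointable.

*Step 3.* The arrow $\alpha$ is the colimit of the semisimplicial diagram $(LU)^{\bullet+1}\alpha$. Each term has a right adjoint, since $U\alpha$ does. The face maps in degree $j\ge1$ are $(LU)^i\epsilon_L(LU)^{j-i}$ for $0\le i\le j$.

For $i<j$, the face square is the naturality square of an enriched transformation at the left adjoint $U\alpha$. Such a square is always adjointable. For $i=j$, it is the image of (4) under $(LU)^{j-1}L$, so it is adjointable too.

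A natural transformation whose components are left adjoints and whose squares are adjointable is a left adjoint in the 2-category of diagrams [Ha, Theorem 4.6]. Taking colimits in $P\mathcal E$ is an enriched functor, so it preserves this adjunction. Hence $\alpha$ has a right adjoint. ∎

**Proof of A(2).** We use induction on $n$; the case $n=0$ is vacuous. Let $\mathcal E$ be obtained by applying $P_{n-1}$ to the hom-objects of $C$, so that $P_nC=P\mathcal E$.

We first show that each representable $h_x:1\to P_nC$ is $R_n$. Its right adjoint is evaluation at $x$, which suffices for $n=1$. Let $n\ge2$.

The unit of $h_x$ is $P_{n-1}$ applied to the functor $1\to C(x,x)$ selecting the identity. It is $R_{n-1}$ by induction.

The counit of $h_x$ is a morphism in $P(\mathcal E^{\rm op}\otimes\mathcal E)$. Its values are $P_{n-1}$ applied to the composition functors
$$C(w,x)\otimes C(x,z)\to C(w,z).$$
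These values are $R_{n-1}$ by induction. The hom-objects of $\mathcal E^{\rm op}\otimes\mathcal E$ are generated by the 1-morphisms of $C^{\rm op}\otimes C$. These have right adjoints, because the 1-morphisms of $C$ have both adjoints. By Lemma 5.2 the counit is $R_{n-1}$.

So every $h_x$ is $R_n$, and $L$ is an $R_n$-cover by Lemma 3.3. The same holds for $D$. The components of $(P_nf)L$ are the representables $h_{f(x)}$, so $(P_nf)L$ is $R_n$. By Theorem 4.4(a), $P_nf$ is $R_n$. ∎

**Proof of A(1).** For $n=1$ this is (P3). For $n\ge2$, we have just seen that $L$ is $R_n$. By induction, every $P_{n-1}(C(x,y))$ is $(n-1)$-dualizable. By Proposition 5.1, the evaluation and coevaluation of $P_nC$ are $R_{n-1}$. Apply Lemma 3.2. ∎

**Proof of A(3).** Let $L_C$ and $L_D$ be the $R_n$-covers indexed by sets $S$ and $T$ of objects of $C$ and $D$. By Theorem 4.4(a),(b) and Lemma 3.1, $F$ is $R_m$ if and only if the matrix $L_D^RFL_C$ is.

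If $F$ is $R_m$, then so is each entry $F(c)(d)=h_d^RFh_c$. Conversely, the matrix factors as
$$1^{\oplus S}\xrightarrow{\ \mathrm{pr}^*\ }1^{\oplus S\times T}\xrightarrow{\ \bigoplus F(c)(d)\ }1^{\oplus S\times T}\xrightarrow{\ \mathrm{pr}_!\ }1^{\oplus T}.$$
Since $m<n$, Lemma 3.3 shows that it is $R_m$ when its entries are. Conclude with Lemma 3.2. ∎

**Remark 5.3.** The adjoint hypothesis cannot be dropped from A(2). Suppose $n\geq 2$ and $h_x$ is $R_2$, and let $a:x\to y$ be a 1-morphism of $C$. Its image in $P_nC$ factors as
$$h_x\longrightarrow h_xh_x^Rh_y\longrightarrow h_y.$$
The first map is a whiskering of the representable $1\to P_{n-1}(C(x,y))$ at $a$, and the second is a whiskering of $\epsilon_{h_x}$. Both have right adjoints, so $a$ acquires a right adjoint in $P_nC$. This is false for the walking arrow with $\mathcal V=\mathcal S$.

## 6. Proof of Theorem B

Write $\eta_f^m$ for the $m$-fold iterated unit of $f$. The next lemma is an algebraic form of the principle, from [L, §3.4], that there is one dualizability condition for each handle index.

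**Lemma 6.1.** *Let $f:x\to y$ be $R_m$ in a $\mathsf V_k$-category, where $1\le m<k$. Then $f$ is $R_{m+1}$ if and only if $\epsilon_f$ is $R_m$ and $\eta_f^m$ has a right adjoint.*

*Proof.* The conditions are clearly necessary, and for $m=1$ they are the definition. Let $m\ge2$ and assume them. Write $\eta=\eta_f$ and $\epsilon=\epsilon_f$. We must show that $\eta$ is $R_m$. By induction, it suffices to show that $\epsilon_\eta$ is $R_{m-1}$.

Put $a=f\eta$ and $b=\epsilon f$. These are composable morphisms of $\mathcal B(x,y)$. Writing composition in $\mathcal B(x,y)$ by juxtaposition, we have $ba\simeq1_f$. Formula (1) and a triangle identity give
$$b\,\epsilon_a=(\epsilon_{ba}\,b)\circ(ba\,a^R\eta_b).$$
The counit $\epsilon_{ba}$ is invertible. The unit $\eta_b$ is a whiskering of $\eta_\epsilon$, which is $R_{m-1}$. So $b\,\epsilon_a$ is $R_{m-1}$.

The adjunction $f\dashv f^R$ gives an enriched equivalence
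$$\mathrm{Hom}(f^Rf,f^Rf)\xrightarrow{\ \simeq\ }\mathrm{Hom}(ff^Rf,f),\qquad h\mapsto(\epsilon f)\circ(fh).$$
It carries $\epsilon_\eta$ to $b\,\epsilon_a$. Hence $\epsilon_\eta$ is $R_{m-1}$. ∎

**Proof of Theorem B.** Regard $X=P_nC$ as an endomorphism of the unit of $\mathsf V_{n+1}$. It is $R_n$ by Theorem A. By Lemmas 3.2 and 6.1, it is $(n+1)$-dualizable if and only if $\mathrm{ev}_X$ is $R_n$ and $\eta_X^n$ has a right adjoint.

The cover $L$ is $R_n$. By Proposition 5.1(1), whose proof also applies to $n=1$, the first condition says that every $P_{n-1}(C(x,y))$ is $n$-dualizable.

For the second condition, note that $\eta_X:1\to\mathrm{End}(X)$ selects the identity. If a morphism $e:1\to Y$ has a right adjoint, that adjoint is $Y(e,-)$, and its unit $1\to Y(e,e)$ again selects the identity. So $\eta_X^n$ is the morphism of $1\mathrm{Pr}_{\mathcal V}$ selecting the unit of the center of $X$. It has a right adjoint exactly when $C$ is smooth.

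The theorem follows by induction on $n$. ∎

## 7. Proof of Theorem C

Put $X_1=A$ and $X_{j+1}=P(BX_j)$, the category of $X_j$-modules in $\mathsf V_j$. Then $X_j$ is an $E_{k+1-j}$-algebra in $\mathsf V_j$. Let $p_j:1\to X_j$ be its unit and, for $j\le k$, let $\mu_j$ be its multiplication. We prove the following statement by induction for $1\le j\le k+1$.

> $(*_j)$ The object $X_j$ is $j$-dualizable and $p_j$ is $R_{j-1}$. If $j\le k$, then $\mu_j$ is $R_j$ as a map of bimodules.

The statement $(*_1)$ is local rigidity. Assume $(*_j)$ with $j\le k$, and put $X=X_{j+1}$ and $p=p_{j+1}$.

The morphism $p$ is the cover of (P2). Its adjunction unit is $p_j$, and its counit is the bimodule map $\mu_j$. So $p$ and $\epsilon_p$ are both $R_j$. By Proposition 5.1 and Lemma 3.2, $X$ is $(j+1)$-dualizable.

Now suppose $j+1\le k$, and put $\mu=\mu_{j+1}$ and $q=p\otimes p$. Then $q$ is a cover and $\mu q\simeq p$. By Lemma 4.3(1), $\mu$ has a right adjoint. By Lemma 4.2, $\epsilon_q=\epsilon_p\otimes\epsilon_p$ is an $R_j$-cover. We have
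$$\epsilon_\mu\circ(\mu\epsilon_q\mu^R)\simeq\epsilon_p,\qquad
\eta_\mu\circ(\epsilon_q\epsilon_q)=(\epsilon_q\mu^R\mu\epsilon_q)\circ\big(q\,(q^R\eta_\mu q)\,q^R\big).$$

Here $q^R\eta_\mu q:X_j\otimes X_j\to X_j$ is the map that $\mu$ induces on endomorphisms of the unit. By the Eckmann–Hilton argument it is equivalent to $\mu_j$, so it is $R_j$. Both right sides are therefore $R_j$. By Theorem 4.4(a), so are $\epsilon_\mu$ and $\eta_\mu$. Thus $\mu$ is $R_{j+1}$ in $\mathsf V_{j+1}$.

Finally, $X$ is generated by its unit under colimits and tensors. So Lemma 5.2 applies to $(BX)^{\rm op}\otimes BX$, and $\mu$ is $R_{j+1}$ as a map of bimodules. This proves $(*_{j+1})$. The statement $(*_{k+1})$ gives the theorem. ∎

## 8. Proof of Theorem D

For a symmetric monoidal higher category $\mathcal D$, let $\mathcal D^d$ be its space of $n$-dualizable objects. Write $N_k$ for the space of chains of $k$ composable morphisms. We use two inputs.

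**The cobordism hypothesis** [L, Theorem 2.4.18, for a trivial bundle]. For a space $T$, let $\mathrm{Bord}_n^T$ be the bordism $n$-category of framed manifolds with a map to $T$. Evaluation on points is an equivalence
$$\mathrm{Map}^\otimes(\mathrm{Bord}_n^T,\mathcal D)\simeq\mathrm{Map}(T,\mathcal D^d).$$

**Oplax arrow categories** [JS, §§5–7]. A symmetric monoidal higher category $\mathcal C$ determines a Segal object $\mathcal C_{[\bullet]}$ in symmetric monoidal higher categories, in which $\mathcal C_{[1]}$ is the oplax arrow category. It has the following properties.

- Naturally in $k$, the space of objects of $\mathcal C_{[k]}$ is $N_k\mathcal C$, and that of $\Omega^n\mathcal C_{[k]}$ is $N_k\Omega^n\mathcal C$. Here $\Omega$ denotes endomorphisms of the unit.
- An object of $\mathcal C_{[k]}$ is $n$-dualizable if and only if its vertices are $n$-dualizable and its edges are $R_n$. This is proved in [JS, §7] for $k=1$, and follows in general from the Segal condition.

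Put $\mathcal C=n\mathrm{Pr}_{\mathcal V}$ and $\mathcal A=\mathrm{Cat}_n^{\rm adj}(\mathcal V)$. Then $\Omega^n\mathcal C=\mathcal V$.

**Proof of (1).** By Theorem A(1),(2), the symmetric monoidal functor $P_n$ gives a map of simplicial $E_\infty$-spaces
$$N_\bullet\mathcal A\longrightarrow\mathcal C_{[\bullet]}^d\simeq\mathrm{Map}^\otimes(\mathrm{Bord}_n^{*},\mathcal C_{[\bullet]}).\tag{5}$$
Evaluation on closed $n$-manifolds maps the right side to
$$\mathrm{Map}_{E_\infty}(\mathrm{Mfd}_n,N_\bullet\mathcal V)=N_\bullet\mathrm{Fun}^\otimes(\mathrm{Mfd}_n,\mathcal V).$$
The composite defines $\int$.

**Proof of (2).** Let $\mathcal E$ be an enriched category. Taking the trace of the bar resolution $1\simeq|(LU)^{\bullet+1}|$ identifies $\dim P\mathcal E$ with the cyclic nerve
$$\mathrm{HH}(\mathcal E)=\Big|\,[j]\mapsto\coprod_{x_0,\dots,x_j}\mathcal E(x_0,x_1)\otimes\cdots\otimes\mathcal E(x_j,x_0)\Big|;$$
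see [Be2]. Since $P_{n-1}$ preserves tensor products and small colimits, we obtain
$$\dim P_nE\simeq P_{n-1}\mathrm{HH}(E)\qquad\text{for every }E\in\mathrm{Cat}_n(\mathcal V).$$

If $Z$ is a framed field theory, its reduction $Z(S^1\times-)$ along the Lie-framed circle has value $\dim Z(\mathrm{pt})$ on the point. Reducing $n$ times gives $\int_{T^n}C\simeq\mathrm{HH}^{\circ n}(C)$.

**Proof of (3).** By definition, $N_k\mathrm{Cov}_n^{\rm op}$ is the moduli space of chains of finite covers
$$M_0\leftarrow M_1\leftarrow\cdots\leftarrow M_k,$$
where $M_0$ is closed and framed and the other terms carry the pulled-back framing. Let $\mathrm{Bord}_{[k]}$ be the bordism $n$-category of such chains of framed bordisms. Forgetting and repeating terms makes $\mathrm{Bord}_{[\bullet]}$ a simplicial symmetric monoidal $n$-category.

Chains of covers are classified by maps to the groupoid $T_k$ of chains of finite sets $*\leftarrow S_1\leftarrow\cdots\leftarrow S_k$. So $\mathrm{Bord}_{[k]}\simeq\mathrm{Bord}_n^{T_k}$.

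Chains of positively framed points give a simplicial map $N_\bullet\mathrm{Fin}^{\rm op}\to\mathrm{Bord}_{[\bullet]}$. Under disjoint union, $N_k\mathrm{Fin}^{\rm op}$ is the free $E_\infty$-space on $T_k$: decompose a chain into its fibers over $S_0$. The cobordism hypothesis therefore says that restriction is an equivalence
$$\mathrm{Map}^\otimes(\mathrm{Bord}_{[k]},\mathcal D)\simeq\mathrm{Map}_{E_\infty}(N_k\mathrm{Fin}^{\rm op},\mathcal D^d),\tag{6}$$
natural in $k$ and $\mathcal D$.

Now let $\mathcal V=\mathcal S$, so that $\mathcal A$ is cartesian monoidal. The functor
$$\mathcal A\times\mathrm{Fin}^{\rm op}\to\mathcal A,\qquad(C,S)\mapsto C^S$$
is symmetric monoidal in $S$. Composing its nerve with (5) gives a point of the end
$$\int_{[k]\in\Delta}\mathrm{Map}\big(N_k\mathcal A,\ \mathrm{Map}_{E_\infty}(N_k\mathrm{Fin}^{\rm op},\mathcal C_{[k]}^d)\big).$$
Apply the inverse of (6) and evaluate on closed $n$-manifolds. This gives a point of
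$$\int_{[k]\in\Delta}\mathrm{Map}\big(N_k\mathcal A,\ \mathrm{Map}_{E_\infty}(N_k\mathrm{Cov}_n^{\rm op},N_k\mathcal S)\big).$$
Such a point is a functor $\mathcal A\to\mathrm{Fun}^\otimes(\mathrm{Cov}_n^{\rm op},\mathcal S)$. Restricting to chains of identity covers recovers the functor of (1).

The terminal $n$-category gives the trivial field theory, so $\int_{(-)}*$ is the terminal functor. Functoriality in $C$ now gives the trace
$$\mathrm{Obj}(C)=\mathrm{Map}(*,C)\longrightarrow\mathrm{Nat}\big(\textstyle\int_{(-)}*,\int_{(-)}C\big)=\displaystyle\lim_{M\in\mathrm{Cov}_n^{\rm op}}\textstyle\int_MC.\qquad∎$$

## References

- [AF] D. Ayala, J. Francis, *The cobordism hypothesis*, arXiv:1705.02240.
- [AFH] D. Ayala, J. Francis, A. Howard, *Natural symmetries of secondary Hochschild homology*, arXiv:2111.08798.
- [AFR] D. Ayala, J. Francis, N. Rozenblyum, *Factorization homology I: Higher categories*, Adv. Math. 333 (2018).
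- [AMR] D. Ayala, A. Mazel-Gee, N. Rozenblyum, *Symmetries of the cyclic nerve*, arXiv:2405.03897.
- [Ao] K. Aoki, *Higher presentable categories and limits*, arXiv:2510.13503.
- [Ar] M. Araújo, *Coherence for 3-dualizable objects*, thesis, Oxford, 2017.
- [Be1] J. Berman, *Enriched ∞-categories I: enriched presheaves*, arXiv:2008.11323.
- [Be2] J. Berman, *THH and traces of enriched categories*, Int. Math. Res. Not. (2022).
- [BJS] A. Brochier, D. Jordan, N. Snyder, *On dualizability of braided tensor categories*, Compos. Math. 157 (2021).
- [BN] D. Ben-Zvi, D. Nadler, *The character theory of a complex group*, arXiv:0904.1247.
- [BV] P. Bustillo Vazquez, *Fully-dualizable and invertible $\mathcal E_n$-algebras*, arXiv:2603.05688.
- [De] T. Décoppet, *On the dualizability of fusion 2-categories*, arXiv:2311.16827.
- [DSS] C. Douglas, C. Schommer-Pries, N. Snyder, *Dualizable tensor categories*, Mem. Amer. Math. Soc. 268 (2020).
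- [GJ] D. Gaiotto, T. Johnson-Freyd, *Condensations in higher categories*, arXiv:1905.09566.
- [GP] D. Grady, D. Pavlov, *The geometric cobordism hypothesis*, arXiv:2111.01095.
- [GS] O. Gwilliam, C. Scheimbauer, *Duals and adjoints in higher Morita categories*, arXiv:1804.10924.
- [HA] J. Lurie, *Higher Algebra*, 2017.
- [Ha] R. Haugseng, *On lax transformations, adjunctions, and monads in $(\infty,2)$-categories*, High. Struct. 5 (2021).
- [He] H. Heine, *An equivalence between enriched ∞-categories and ∞-categories with weak action*, Adv. Math. 417 (2023).
- [Hi] V. Hinich, *Yoneda lemma for enriched ∞-categories*, Adv. Math. 367 (2020).
- [JS] T. Johnson-Freyd, C. Scheimbauer, *(Op)lax natural transformations, twisted quantum field theories, and "even higher" Morita categories*, Adv. Math. 307 (2017).
- [L] J. Lurie, *On the classification of topological field theories*, Current Developments in Mathematics 2008, 129–280.
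- [RV] E. Riehl, D. Verity, *Homotopy coherent adjunctions and the formal theory of monads*, Adv. Math. 286 (2016).
- [RZ] D. Reutter, M. Zetto, *Enriched ∞-categories as marked module categories*, arXiv:2501.07697.
- [Sc] C. Scheimbauer, *Factorization homology as a fully extended topological field theory*, thesis, ETH Zürich, 2014.
- [SSS] C. Scheimbauer, P. Steffens, W. Stewart, *On dualizability and invertibility in the higher Morita category*, arXiv:2607.16953.
- [St] G. Stefanich, *Presentable $(\infty,n)$-categories*, arXiv:2011.03035.
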